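\documentclass{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\ev}{ev}
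\DeclareMathOperator{\ch}{ch}

\title{Positivity in Noncommutative Hodge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the logarithmic Kodaira--Spencer Higgs sheaf of any algebraic family of smooth and proper dg categories over $\C$ with unipotent local monodromy is locally free and semistable, with vanishing Chern classes. Consequently the theorem of the fixed part, Fujita--Kawamata semipositivity and Koll\'ar's vanishing theorem hold for periodic cyclic homology, with no assumption that the family comes from varieties. If a single fibre is an admissible subcategory of the derived category of a smooth projective variety, we prove that the Getzler--Gauss--Manin connection is semisimple. For Calabi--Yau categories this gives an Arakelov inequality and hyperbolicity of the base. The main step is to show that the divided cyclotomic Frobenius extends across the boundary of the base, where the family itself does not extend.
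\end{abstract}

\maketitle

\section{Introduction}

This paper establishes global theorems of Hodge theory for the periodic cyclic homology of an arbitrary family of smooth and proper dg categories. For families of projective varieties, such theorems are deduced from the Hodge metric \cite{Gri,Sch,Del}. Katzarkov, Kontsevich and Pantev \cite{KKP} proposed a Hodge theory for dg categories. The Betti structure it requires is still conjectural \cite{Bla}, and the global theory has been available only for families that embed in a family of varieties \cite{Per}. Our substitute for the metric is the cyclotomic Frobenius. Rezchikov \cite{Rez} used it to compute the $p$-curvature of the Getzler--Gauss--Manin connection. We show that it also controls the Hodge filtration at infinity.

To formulate the results, let $S$ be a smooth connected quasi-projective complex variety, and let $\CC$ be a smooth and proper $S$-linear dg category. Fix $\epsilon\in\{0,1\}$ and put $V=HP_\epsilon(\CC/S)$. By Kaledin's theorem \cite{Kal}, \cite[Theorem 1.3]{Mat}, $V$ is a vector bundle with a Hodge filtration by subbundles $F^i$, and
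\[ F^i/F^{i+1}=HH_{\epsilon+2i}(\CC/S). \]
The Getzler--Gauss--Manin connection $\nabla$ \cite{Get} is flat and satisfies $\nabla F^i\subset F^{i-1}\otimes\Omega^1_S$. Its associated graded is, up to sign, the cap product with the Kodaira--Spencer class $\kappa\in HH^2(\CC/S)\otimes\Omega^1_S$. Petrov, Vaintrob and Vologodsky \cite[Theorem 3]{PVV} proved that $\nabla$ has regular singularities and quasi-unipotent local monodromy.

Choose a smooth projective compactification $\bar S$ with simple normal crossing boundary $D$. When the local monodromies are unipotent, which can be arranged by a finite cover, let $\bar V$ be Deligne's extension with nilpotent residues. Let $\bar F^i\subset \bar V$ consist of the sections that lie in $F^i$ over $S$. We obtain a torsion-free logarithmic Higgs sheaf
\begin{equation}
\bar E=\bigoplus_i\bar E^i,\qquad \bar E^i=\bar F^i/\bar F^{i+1},\qquad \theta=\gr\nabla\colon \bar E^i\to\bar E^{i-1}\otimes\Omega^1_{\bar S}(\log D).
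\end{equation}
Unipotence is assumed whenever $\bar E$ is mentioned.

\begin{theorem}\label{thm:main}
For every smooth and proper $S$-linear dg category $\CC$ with unipotent local monodromy, the following hold.
\begin{enumerate}[(a)]
\item The Higgs sheaf $(\bar E,\theta)$ is locally free, its rational Chern classes vanish, and it is slope semistable for every polarization of $\bar S$.
\item Suppose $S$ is a curve, and let $W$ be an irreducible subquotient of $(V,\nabla)$ with the induced filtration. Then the Higgs bundle $\gr\bar W$ is stable of degree zero.
\end{enumerate}
\end{theorem}

Local freeness says that the Hodge filtration extends to a filtration by subbundles. This is the algebraic content of Schmid's nilpotent orbit theorem. Part (b) and Simpson's correspondence \cite{Sim} show that over a curve, $\bar E$ is an iterated extension of the Higgs bundles of polarized complex variations of Hodge structure.

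Write $\bar\HT$ for the nonzero piece $\bar E^i$ with $i$ largest. It plays the role of the direct image of the relative canonical bundle.

\begin{corollary}\label{cor:package}
Let $\CC$ be any smooth and proper $S$-linear dg category.
\begin{enumerate}[(a)]
\item \emph{(Fixed part.)} For every flat subbundle $W\subset V$, the dimension of $W_s\cap F^i_s$ is independent of $s\in S$. In particular, a global flat section that lies in $F^i$ at one point lies in $F^i$ everywhere, and $\kappa$ acts by zero on $HH_*(\CC/S)$ if $S$ is simply connected.
\item \emph{(Semipositivity.)} The bundles $\bar\HT$ and $\det\bar F^i$ are nef on $\bar S$.
\item \emph{(Vanishing.)} If $\mathcal L$ is an ample line bundle, then $H^j(\bar S,\omega_{\bar S}(D)\otimes\bar\HT\otimes\mathcal L)=0$ for $j>0$.
\end{enumerate}
\end{corollary}

Call a dg category \emph{geometric} if it is an admissible subcategory of $\Perf(X)$ for a smooth projective variety $X$. Our second theorem asks this of only one fibre, and does not require the embedding to deform. It therefore applies to every algebraic deformation of $\Perf(X)$, including those in noncommutative directions.

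\begin{theorem}\label{thm:semisimple}
Suppose that one fibre of $\CC$ is geometric. Then $(V,\nabla)$ is semisimple, and so is its pullback to any smooth variety mapping to $S$. For the pullback to a curve, the Higgs bundle $(\bar E,\theta)$ is polystable, and hence underlies a polarized complex variation of Hodge structure.
\end{theorem}

A smooth and proper category is \emph{connected Calabi--Yau of dimension $n$} if its Serre functor is $[n]$, $HH^0=\C$ and $HH^{<0}=0$. In a family of such categories, with $\epsilon\equiv n$ modulo $2$, the bundle $\bar\HT$ extends the line bundle $HH_n(\CC/S)$.

\begin{corollary}\label{cor:cy}
Let $\CC$ be a family of connected Calabi--Yau categories of dimension $n$ over a curve $S$, with $\kappa\neq0$ and unipotent local monodromy. Then
\[ 0\le\deg\bar\HT\le\tfrac n2\bigl(2g(\bar S)-2+\#D\bigr). \]
If $\CC$ is pulled back from a family with a geometric fibre, then $\deg\bar\HT>0$, and so $S$ is hyperbolic.
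\end{corollary}

\begin{remark}
We do not construct a Betti structure or a flat Hermitian form on $V$. The variations of Hodge structure above have the same Higgs bundles as $V$ or its constituents, but we do not prove that their local systems agree with those of $\nabla$. We make no claim of semisimplicity without a hypothesis on a fibre.
\end{remark}

\begin{remark}
Under the assumptions of \cite{Rez}, the Fukaya category of a symplectic Calabi--Yau manifold is smooth and proper over $\Q((q))$, and its Getzler--Gauss--Manin connection is the quantum connection. By \cite{Toe} the category descends to a finitely generated subring. The quantum connection is then the restriction, to a formal punctured disc, of an algebraic connection to which Theorem \ref{thm:main} and Corollary \ref{cor:package} apply.
\end{remark}

The closest earlier result is \cite[Theorem 1]{PVV}. For large $p$ it identifies $(V,\nabla)$ modulo $p$, on an affine base, with the inverse Cartier transform of $(\gr V,\theta)$. The papers \cite{Rez,Che} give other approaches to the resulting formula for the $p$-curvature. On a \emph{complete} base such an identification implies semistability, by an argument of Ogus and Vologodsky \cite{OV} that was developed further in \cite{LSZ,Lan}. We use that argument in Section \ref{sec:semistable}.

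On an open curve the identification modulo $p$ cannot suffice. Take a Gauss--Manin connection of rank two with $\theta\ne0$, and replace $F^1$ by any other line subbundle that is not flat. On a small affine open set the Higgs bundle is unchanged up to isomorphism, while the degree of $\bar F^1$ can be made arbitrarily negative. For varieties one controls the boundary by semistable reduction, for which no categorical analog is known.

We therefore work $p$-adically. We choose a model of $\CC$ across the boundary which is not proper, but over which the evaluation pairing has no poles. The Chern character of the diagonal has poles of linearly growing order, and its coefficients are divisible by factorials. These two facts bound the poles of Frobenius modulo $p^j$ linearly in $j$. Since Frobenius is horizontal and the residues are nilpotent, it then has no poles at all. That linear growth should appear here is suggested by Efimov's computation of the refined negative cyclic homology of $\Q[x^{\pm1}]$ over $\Q[x]$ \cite{Efi}; our argument is direct and does not use his theory. The use of lifts to the sphere follows \cite{Mat,Rez}.

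\medskip
\paragraph{\bf Summary of paper.} Section \ref{sec:background} fixes conventions. Section \ref{sec:frobenius} constructs the divided Frobenius over a curve. Section \ref{sec:poles} bounds its poles, using a lemma on idempotents from Appendix \ref{app:idempotent}, and Section \ref{sec:boundary} removes them. Section \ref{sec:semistable} proves Theorem \ref{thm:main} and Corollary \ref{cor:package}. Section \ref{sec:weights} proves Theorem \ref{thm:semisimple} and Corollary \ref{cor:cy}.

\section{Background and Conventions}\label{sec:background}

Gradings are homological, and all constructions on complexes and spectra are derived. A \emph{finite cell} dg algebra is one that is free as a graded algebra on finitely many generators $x_k$, with $dx_k$ a polynomial in the earlier generators.

\subsection{Circle actions}
We regard a complex $M$ of abelian groups with $S^1$-action as a local system on $\CP^\infty$. Write $\Gamma_m(M)$ for its sections over $\CP^{m-1}$, where $1\le m\le\infty$. Thus $\Gamma_\infty(M)=M^{hS^1}$ is a module over $\Z[u]$ with $|u|=-2$, and
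\[ \Gamma_m(M)=M^{hS^1}/u^m,\qquad M^{tS^1}=M^{hS^1}[u^{-1}]. \]
If $M$ has no homology above degree $d$, then neither does $\Gamma_m(M)$. For $l\le\infty$, the Thom isomorphism gives an exact sequence
\begin{equation}\label{eq:obstruction}
\pi_a\Gamma_{m+l}(M)\to\pi_a\Gamma_m(M)\xrightarrow{\;o\;}\pi_{a+2m-1}\Gamma_l(M).
\end{equation}
It is natural for maps of local systems on $\CP^{m+l-1}$. Such a map acts on the last term through its restriction to $\CP^{l-1}$.

We have $M^{tC_p}=M^{tS^1}/p$ \cite[Lemma IV.4.12]{NS}, and the Euler class of $S^1/C_p$ is $pu$. Hence $(M^{tC_p})^{h(S^1/C_p)}$ is the $p$-completion of $M^{tS^1}$.

We write $HC^-=HH^{hS^1}$ and $HP=HH^{tS^1}$, so that $F^i=u^iHC^-_{\epsilon+2i}$. Hochschild homology is symmetric monoidal. If $A$ is smooth and proper, then $HH(A)$ and $HH(A^{\op})$ are therefore dual as $S^1$-complexes. The pairing $\langle-,-\rangle$ is induced by the diagonal bimodule, and the coevaluation is its Chern character $\ch(A)$.

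\subsection{Relative cyclotomic structures}\label{sec:cyclotomic}
Let $P$ be a commutative monoid and $\tilde B$ an algebra over $\Sph[P]=\Sigma^\infty_+P$. Then $THH(\tilde B/\Sph[P])$ has a cyclotomic Frobenius, which is semilinear over the $p$-th power map of $P$. It is natural in $(P,\tilde B)$ and lax symmetric monoidal; see \cite[\S11.1]{BMS}, where $P=\mathbb N$, and \cite{Rez}. Put $B=\tilde B\otimes\Z$. Tensoring with $\Z$, with its trivial cyclotomic structure, gives
\begin{equation}\label{eq:frobenius}
\varphi\colon HH(B/\Z[P])\to HH(B/\Z[P])^{tC_p}.
\end{equation}
On homotopy fixed points this is a map $\varphi\colon HC^-(B/\Z[P])\to HP(B/\Z[P])^\wedge_p$, with $\varphi(u)=pu$.

\subsection{Arithmetic models}\label{sec:models}
Let $Y$ be a smooth geometrically connected curve over a number field $K$, carrying a smooth and proper family $\CC$, and mark finitely many $K$-points. Choose a rational function $z$ on the compactification $\bar Y$ whose fibre over $1$ is reduced, lies in $Y$, and contains the marked points. After shrinking around this fibre, $Y$ is finite \'etale over an open subset of $\mathbb G_{m,\Q}$. So for some $N$ we have rings
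\[ \Lambda=\Z[1/N][z],\qquad R_0=\Lambda[1/f],\qquad R\text{ finite \'etale over }R_0,\qquad Y=\operatorname{Spec}R_\Q. \]
Here $f$ is $z$ times a monic polynomial with invertible constant term. We will enlarge $N$ finitely many times. The letter $p$ always denotes an odd prime not dividing $N$.

There is a unique \'etale $\Sph[1/N][z]$-algebra $\tilde R$ with $\pi_0\tilde R=R$ \cite[\S7.5]{HA}, and the colimit of these rings over $N$ is $R_\Q$. Smooth and proper algebras descend along filtered colimits of commutative ring spectra \cite{Toe}, \cite[\S11.4]{SAG}. So we may assume that $\CC=\Perf(A_\Q)$, where $A=\tilde A\otimes\Z$ for a smooth and proper $\tilde R$-algebra $\tilde A$.

Since $R$ is \'etale over $\Lambda$, Hochschild homology of $A$ relative to $\Lambda$, $R_0$ or $R$ is the same; we denote it by $HH(A)$. Enlarging $N$, we may assume that its homology groups are projective over $R$ and free over $R_0$. Its circle action is then trivial, because the differentials of the Hodge-to-de Rham spectral sequence vanish rationally. We keep the notation $V=HP_\epsilon(A)$ and $E=\gr V$. For $a\ll0$ with $a\equiv\epsilon$ modulo $2$, we identify $V$ with $HC^-_a(A)$.

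\subsection{The connection}\label{sec:connection}
Let $\Lambda^{(2)}=\Z[1/N][z_1,z_2]$ act on $A$ through $z_1,z_2\mapsto z$, and put $\delta=z_2-z_1$. The two inclusions $\Lambda\to\Lambda^{(2)}$ induce maps
\[ \iota_1,\iota_2\colon HH(A)\to HH(A/\Lambda^{(2)}). \]
Each of them identifies the target with $HH(A)\otimes_RHH(R/\Lambda^{(2)})$. The ring $\mathcal D=HC^-_0(R/\Lambda^{(2)})$ is the completed divided power algebra $\prod_jR\,\delta^j/j!$, and its divided power filtration is $\Fil^j=u^jHC^-_{2j}$ \cite{Ant}. So for $a\ll0$, each $\iota_k$ identifies $HC^-_a(A/\Lambda^{(2)})$ with $V\otimes_R\mathcal D$. The connection is determined by
\begin{equation}\label{eq:connection}
\iota_2(v)\equiv\iota_1(v)+\delta\,\iota_1(\nabla_{\partial_z}v)\pmod{\Fil^2}.
\end{equation}

Let us check that this is Getzler's connection. We may tensor with $\Q$. Let $p_1,p_2\colon R\to R'$ be the two maps to the first-order neighbourhood of the diagonal, and let $A'=p_2^*A$. By \cite[\S3]{PVV}, as recalled in \cite{Rez}, Getzler's connection is encoded by the composite
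\[ HP(A/R)\xleftarrow{\sim}HP(A'/R)\to HP(A'/R'), \]
where $R$ acts through $p_1$. Follow this by the map $HP(A'/R')\to HP(A/R')$, which is an isomorphism by nilinvariance. By functoriality the result is the map induced by $p_1$. This is \eqref{eq:connection}.

\section{The divided Frobenius}\label{sec:frobenius}

Here we show that \eqref{eq:frobenius} makes $V$ a $p$-adic Fontaine--Laffaille module. Modulo $p$, this is the spectral counterpart of \cite[Theorem 1]{PVV} studied in \cite{Rez}. Hats denote $p$-adic completion, and $\Fr$ denotes the absolute Frobenius.

On $HC^-_0(R/\Lambda)=R$, the map $\varphi$ defines an endomorphism $\sigma$ of $\hat R$ with $\sigma(z)=z^p$. It lifts $\Fr$, because the Tate-valued Frobenius is the $p$-th power map on $\pi_0$ \cite[\S IV.1]{NS}. Define $\sigma$-linear maps
\[ \varphi_i\colon F^i\to\hat V,\qquad\varphi_i(v)=u^i\varphi(u^{-i}v). \]
Since $\varphi(u)=pu$, we have $\varphi_i=p\varphi_{i+1}$ on $F^{i+1}$. So the maps $p^i\varphi_i$ are restrictions of one map $\Phi\colon\hat V\to\hat V[1/p]$. It sends the lattice
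\[ V^\sharp=\sum_ip^{-i}F^i\hat V \]
into $\hat V$. We have $V^\sharp/p=E/p$, and $p\nabla$ preserves $V^\sharp$ and reduces to $\theta$. The pullback connection therefore preserves $\sigma^*V^\sharp$. Modulo $p$ it is
\begin{equation}\label{eq:cartier}
\nabla^{\mathrm{can}}_{\partial_z}+z^{p-1}\Fr^*\Theta\quad\text{on }\Fr^*(E/p),\qquad\text{where }\Theta=\theta(\partial_z).
\end{equation}

\begin{proposition}\label{prop:FL}
The map $\Phi\colon\sigma^*V^\sharp\to\hat V$ is a horizontal isomorphism.
\end{proposition}

\begin{proof}
Modulo $p$, this map is $\pi_\epsilon$ of the linearization of $\varphi$,
\[ HH(A)\otimes_{R,\varphi}R^{tC_p}\to HH(A)^{tC_p}. \]
Regard both sides as functors on smooth and proper $\tilde R$-linear categories. The left side is symmetric monoidal. An $S^1$-complex that is perfect over the regular ring $R$ is a finite extension of its homology modules, so it lies in the thick subcategory generated by $R$. Hence the right side is symmetric monoidal too. A monoidal transformation is invertible on dualizable objects (compare \cite[Proposition 4.6]{AMN} and \cite{Mat,Rez}). So $\Phi$ is an isomorphism modulo $p$, and hence an isomorphism.

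The maps $\iota_1$ and $\iota_2$ come from maps of monoids $\mathbb N\to\mathbb N^2$, so they commute with $\varphi$. Consider the ring map
\[ \mathcal D\xrightarrow{\varphi}\mathcal D^\wedge_p\to\hat R[\delta]/\delta^2. \]
It sends $\delta$ to the class of $z_2^p-z_1^p$, which is $pz^{p-1}\delta$. It kills $\delta^j/j!$ for $j\ge2$, since the target is torsion-free. It sends $\Fil^j=u^jHC^-_{2j}$ to multiples of $p^j$. Hence it kills $\Fil^2$. Applying $\varphi$ to \eqref{eq:connection} now gives
\[ \nabla_{\partial_z}\Phi(v)=pz^{p-1}\Phi(\nabla_{\partial_z}v).\qedhere \]
\end{proof}

\section{Bounding the poles of Frobenius}\label{sec:poles}

Let $R_0^\dagger\subset\hat R_0$ consist of the functions whose reduction modulo $p^j$ has poles of order $O(j)$ along $f=0$ and at $z=\infty$. Put $R^\dagger=R\otimes_{R_0}R_0^\dagger$ and $V^\dagger=V\otimes_RR^\dagger$. This is the weak completion of Monsky and Washnitzer. The lift $\sigma$ preserves $R^\dagger$, and $p$ lies in its Jacobson radical. This section proves the following estimate.

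\begin{proposition}\label{prop:poles}
After enlarging $N$, the isomorphism $\Phi$ is defined over $R^\dagger$ for every $p$.
\end{proposition}

Throughout the section we view $A$ as a smooth and proper $R_0$-algebra.

\subsection{A model across the boundary}

\begin{lemma}\label{lem:model}
After enlarging $N$, there is a finite cell $\Lambda$-algebra $B$ with a map $r\colon B\to A$, having the following properties.
\begin{enumerate}[(a)]
\item The map $B[1/f]\to A$ has a homotopy section $i$.
\item There is a $B$-bimodule $L$, perfect over $\Lambda$, with $L[1/f]\simeq A$.
\item The generators of $B$ have positive weights, and the differential does not increase weight.
\item The map $r$ lifts to a map $\tilde B\to\tilde A$ of $\Sph[1/N][z]$-algebras.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Corollary 2.13]{TV}, $A$ is a retract of a finite cell algebra $B_0=R_0\langle x_k\rangle$. Choose weights $w_k\ge1$ inductively, so large that each monomial $c\,x_{k_1}\cdots x_{k_m}$ of $dx_k$ satisfies
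\[ w_k\ge\textstyle\sum_jw_{k_j}\qquad\text{and}\qquad f^{w_k-\sum_jw_{k_j}}c\in\Lambda. \]
For each $s\ge1$, the algebra $B_s=\Lambda\langle f^{sw_k}x_k\rangle$ is then a finite cell algebra satisfying (a) and (c). If $\mathcal E$ is an $f$-torsion-free dg $\Lambda$-algebra, any dg map $B_0\to\mathcal E[1/f]$ sends $B_s$ into $\mathcal E$ for large $s$.

After enlarging $N$, choose a finite complex $L$ of finite free $\Lambda$-modules with $L[1/f]\simeq A$. Since $B_0$ is cofibrant, its right action on $A$ is given by a dg map $B_0^{\op}\to\End_\Lambda(L)[1/f]$. So $L$ is a right module over some $B_{s_1}$. This module is perfect, because $B_{s_1}$ is smooth and $L$ is perfect over $\Lambda$. Hence a torsion-free model $\mathcal E$ of $\REnd_{B_{s_1}}(L)$ satisfies $\mathcal E[1/f]\simeq\REnd_{B_0}(A)$. The left action is a dg map $B_0\to\mathcal E[1/f]$, and it sends some $B_{s_2}$ into $\mathcal E$. Take $B=B_s$ with $s\ge s_1,s_2$. This gives (b).

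Finally, finite cell algebras and maps out of them descend along the filtered colimits $\Q[z]=\operatorname{colim}_N\Sph[1/N][z]$ and $\Q[z]=\operatorname{colim}_N\Z[1/N][z]$. This gives (d).
\end{proof}

Put $M=HH(B/\Lambda)$ and $M'=HH(B^{\op}/\Lambda)$. Write $\rho$ for the maps from these to $HH(A)$ and $HH(A^{\op})$. By (b) there is an equivariant pairing without poles,
\begin{equation}\label{eq:ev}
\ev\colon M'\otimes_\Lambda M\to\Lambda,\qquad \ev[1/f]=\langle\rho-,\rho-\rangle.
\end{equation}
By (c), $M$ and $M'$ are filtered by total weight. A normalized Hochschild chain of weight at most $w$ involves at most $w$ generators and $w$ bars. So there is a constant $c\ge1$ such that
\begin{equation}\label{eq:degree}
M_{\le w}\text{ has no homology above degree }cw.
\end{equation}

\subsection{Truncations of the coevaluation}
The coevaluation of $A$ need not lift to $B$, but its truncations do after clearing denominators.

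\begin{lemma}\label{lem:T}
There is an integer $n\ge1$ with the following properties.
\begin{enumerate}[(a)]
\item For each $m\ge1$ there is a map $T_m\colon M\to M_{\le2nm}$ of local systems on $\CP^{m-1}$ with $\rho T_m\simeq f^{2nm}\rho$. For $l\le m$, its restriction to $\CP^{l-1}$ factors through $M_{\le2nl}$.
\item For each $p$ and $j\ge1$ there is a map $T\colon M/p^j\to M_{\le2npj}/p^j$ of local systems on $\CP^\infty$ with $\rho T\simeq f^{2npj}\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B=\bigoplus_wB_{\le w}\tau^w$ be the Rees algebra, and put $\mathcal B^e=\mathcal B\otimes_{\Lambda[\tau]}\mathcal B^{\op}$. Extend the diagonal bimodule of $A$ along $i\otimes i$. The result is a perfect $B[1/f]$-bimodule, so it is the image of a homotopy idempotent $e$ of a finite cell bimodule $X_0$. Clearing denominators in the attaching maps, we find a finite cell weight-graded $\mathcal B^e$-module $X$ with $X[1/f\tau]=X_0[\tau^{\pm1}]$.

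Lemma \ref{lem:idempotent}, with $s=f\tau$, gives $n$ and a weight-graded map
\[ Q=\Z[t,b]/(b^2-tb)\to\REnd(X),\qquad t\mapsto(f\tau)^n,\quad b/t\mapsto e. \]
Here $t$ and $b$ have weight $n$. We obtain a weight-graded equivariant map
\[ \gamma\colon HH(Q/\Z[t])\to HH(\mathcal B^e/\Lambda[\tau]). \]
The weight $w$ part of the target is $(M\otimes M')_{\le w}$, which maps to $M_{\le w}\otimes M'$.

Write $e$ also for $b/t$. In the normalized negative cyclic complex of $Q$, truncate the usual Chern character of $e$:
\[ \chi_m=t^{2m}\Bigl(e+\sum_{0<k<m}(-1)^k\frac{(2k)!}{k!}\,(e-\tfrac12)\otimes e^{\otimes2k}\,u^k\Bigr). \]
This chain has integer coefficients, no poles in $t$, and weight $2nm$. Its boundary is
\[ \pm\frac{(2m-1)!}{(m-1)!}\,t^{2m}\,1\otimes e^{\otimes(2m-1)}\,u^m, \]
which is divisible by $m!\,u^m$. So $\chi_m$ is a cycle modulo $u^m$, and $\chi_{pj}$ is a cycle modulo $p^j$. Also $\chi_m\equiv t^{2(m-l)}\chi_l$ modulo $u^l$. After inverting $t$, the Hochschild homology of $Q$ is concentrated in degree zero, and in both cases the class of $\chi_m$ is $t^{2m}\ch(e)$.

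Thus $\gamma(\chi_m)$ is a section of $M_{\le2nm}\otimes M'$ over $\CP^{m-1}$, and $\rho\otimes\rho$ maps it to $f^{2nm}\ch(A)$. Define $T_m$ as the composite
\[ M\xrightarrow{\gamma(\chi_m)\otimes1}M_{\le2nm}\otimes M'\otimes M\xrightarrow{1\otimes\ev}M_{\le2nm}. \]
By \eqref{eq:ev} and the triangle identity for $HH(A)$, we have $\rho T_m\simeq f^{2nm}\rho$. The congruence between $\chi_m$ and $\chi_l$ shows that $T_m$ restricts to $f^{2n(m-l)}T_l$. Using $\chi_{pj}$ modulo $p^j$ in the same way gives $T$.
\end{proof}

\subsection{Lifting cycles to the model}

\begin{lemma}\label{lem:lift}
Let $v\in HC^-_a(A)$. There is an integer $C$ such that, for all $p$ and $j\ge1$, the class $f^{Cpj}v$ modulo $p^j$ lies in the image of $\pi_a(M/p^j)^{hS^1}$. The same holds for $A^{\op}$ and $M'$.
\end{lemma}

\begin{proof}
Choose $m_0\ge\max(2nc,\,2-a)$ so large that $\pi_a\Gamma_m(HH(A))=HC^-_a(A)$ for all $m\ge m_0$, and likewise modulo every $p^j$. This is possible because $HH(A)$ is bounded. The functor $\Gamma_{m_0}$ commutes with inverting $f$, and $\rho[1/f]$ has an equivariant section. So some $f^{C_0}v$ lifts to $\pi_a\Gamma_{m_0}(M)$.

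Let $\xi\in\pi_a\Gamma_m(M)$ with $m\ge m_0$, and put $l=\lfloor m/2nc\rfloor\ge1$. View $T_{m+l}$ as an endomorphism of $M$. By naturality of \eqref{eq:obstruction} and Lemma \ref{lem:T}(a), the obstruction $o(T_{m+l}\xi)$ comes from $\pi_{a+2m-1}\Gamma_l(M_{\le2nl})$. This group vanishes by \eqref{eq:degree}, since
\[ a+2m-1>m\ge2ncl. \]
So $T_{m+l}\xi$ lifts to a class $\xi'\in\pi_a\Gamma_{m+l}(M)$, and $\rho(\xi')=f^{2n(m+l)}\rho(\xi)$.

Iterate this step, starting from $m_0$. At each step $m$ is multiplied by a factor between $1+1/4nc$ and $2$. The sum of the successive values of $m$ is therefore at most a constant times the last one. Hence there is $C_1$ such that $f^{C_1m}v$ lifts to $\pi_a\Gamma_m(M)$ for every $m\ge m_0$.

Now take $m=\max(m_0,\,2ncpj+1)$, reduce such a lift modulo $p^j$, and apply $T$. By \eqref{eq:obstruction} with $l=\infty$, the obstruction to extending the result over $\CP^\infty$ comes from $\pi_{a+2m-1}\Gamma_\infty(M_{\le2npj}/p^j)$. This group also vanishes by \eqref{eq:degree}. So $f^{C_1m+2npj}v$ lifts as required. The argument is symmetric in $A$ and $A^{\op}$.
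\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poles}]
Take $a\ll0$, $v\in HC^-_a(A)=V$ and $v'\in HC^-_a(A^{\op})$. By Lemma \ref{lem:lift}, with $m=Cpj$, the classes $f^mv$ and $f^mv'$ modulo $p^j$ lift to classes $\xi$ and $\xi'$ on $M/p^j$ and $M'/p^j$. By Lemma \ref{lem:model}(d), $M$ has a Frobenius compatible with $\rho$. So $\varphi(\xi)\in\pi_a(M^{tS^1}/p^j)$ lifts $\sigma(f)^m\varphi(v)$. Omitting powers of $u$, \eqref{eq:ev} gives
\[ f^m\sigma(f)^m\,\langle v',\varphi(v)\rangle\equiv\ev(\xi'\otimes\varphi(\xi))\in\Lambda/p^j. \]
Since $\sigma(f)\equiv f^p$ modulo $p$, the element $\sigma(f)^m$ divides $f^{p(m+j)}$ in $\Lambda/p^j$. So $\langle v',\varphi(v)\rangle$ modulo $p^j$ has poles of order $O(j)$ along $f=0$.

The ring $R_0$ is also a localization of $\Z[1/N][z^{-1}]$. The Frobenius maps relative to $\Sph[z]$ and to $\Sph[z^{-1}]$ both agree with the one relative to $\Sph[z^{\pm1}]$, by naturality in the monoid. Repeating the argument with $z^{-1}$ in place of $z$ bounds the poles at $\infty$.

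The pairing is perfect over $R_0$, so $\varphi(v)\in V^\dagger$. Hence $\Phi$ is defined over $R^\dagger$. It is invertible there because it is invertible modulo $p$.
\end{proof}

\section{The Fontaine--Laffaille structure at the boundary}\label{sec:boundary}

We next extend $\Phi$ over the punctures, compatibly with the Hodge filtration. Assume that the local monodromies on $Y$ are unipotent, and that the points of $D=\bar Y\setminus Y$ are $K$-rational. Shrinking $Y$ only adds punctures with trivial monodromy, and changes neither $\bar V$ nor $\bar F^i$.

Enlarge $N$ so that $(\bar Y,D)$ has good reduction and $(\bar V,\nabla,\bar F^\bullet)$ spreads out, with nilpotent residues and locally free $\bar E$. Let $\ell$ be the difference between the largest and smallest $i$ with $\bar E^i\neq0$. Take $p\ge\ell+2$ split completely in $K$, and replace $R\otimes\Z_p$ by one of its factors. Write $k=\F_p$.

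Fix $x\in D$ with local coordinate $y$. Let $\OO^\dagger$ be the ring of series $\sum_{n\in\Z}a_ny^n$ over $\Z_p$ whose pole order modulo $p^j$ is $O(j)$. Each of them converges on some annulus $\beta<|y|<1$. Expansion at $x$ gives a map $R^\dagger\to\OO^\dagger$. Let $\sigma_x$ be the Frobenius lift $y\mapsto y^p$.

\begin{lemma}\label{lem:disc}
Let $\mathcal V$ be a finite free $\Z_p[[y]]$-module with a logarithmic connection whose residue is nilpotent. Suppose that $\mathcal V$ and $\sigma_x^*\mathcal V$ are horizontally isomorphic over $\OO^\dagger[1/p]$. Then every horizontal map between any two of $\mathcal V$ and $\sigma_x^*\mathcal V$, defined on an annulus $\beta<|y|<1$ over a finite extension of $\Q_p$, extends holomorphically to the disc $|y|<1$.
\end{lemma}

\begin{proof}
Let $G_n$ be the matrix of $y^n\nabla_{\partial_y}^n$. The intrinsic generic radius of convergence at $|y|=\beta$ is
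\[ \min\bigl(1,\ \liminf_n|G_n/n!|_\beta^{-1/n}\bigr). \]
The Frobenius structure forces it to tend to $1$ as $\beta\to1$ \cite[Theorem 17.2.1]{Ked}. It is non-increasing in $\beta$, since $G_n$ has entries in $\Z_p[[y]]$. So it equals $1$ for every $\beta<1$.

By the transfer theorem for a regular singularity with exponents zero \cite[Theorem 13.7.1]{Ked}, $\mathcal V$ then has a basis on the open unit disc in which $y\nabla_{\partial_y}$ has a constant nilpotent matrix. The same follows for $\sigma_x^*\mathcal V$. In these bases, the $n$-th Laurent coefficient of a horizontal map is killed by $n$ plus a nilpotent operator. It therefore vanishes for $n\ne0$.
\end{proof}

\begin{proposition}\label{prop:boundary}
For each $x\in D$ there is $h\in k((y))$ such that the reduction modulo $p$ of $\Phi$, composed with $\exp(h\,\Fr^*\Theta)$, is an isomorphism of lattices
\[ \Phi_x=\Phi\circ\exp(h\,\Fr^*\Theta)\colon\ \Fr^*\bar E\otimes k[[y]]\xrightarrow{\ \sim\ }\bar V\otimes k[[y]]. \]
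\end{proposition}

\begin{proof}
The lifts $\sigma$ and $\sigma_x$ give two maps $R^\dagger\to\OO^\dagger$ that agree modulo $p$. Put $h=(\sigma_x(z)-z^p)/p\in\OO^\dagger$. Taylor's formula defines a horizontal isomorphism
\[ \varepsilon\colon\sigma_x^*V\to\sigma^*V,\qquad\varepsilon(v\otimes1)=\sum_{n\ge0}\frac{(p\nabla_{\partial_z})^nv}{n!}\otimes h^n. \]
The series converges over $\OO^\dagger$, since pole orders grow at most linearly in $n$ and $p$ is odd.

Write $V^\sharp$ now for the lattice $\sum_i p^{-i}F^iV^\dagger$. We have $\nabla_{\partial_z}^nV^\sharp\subset p^{-\ell}V^\sharp$. For $n\ge p$ we have $n-v_p(n!)\ge p-1>\ell$. So $\varepsilon$ identifies $\sigma_x^*V^\sharp$ with $\sigma^*V^\sharp$, and modulo $p$ it is $\exp(h\,\Fr^*\Theta)$. This exponential makes sense because $\Theta^{\ell+1}=0$.

By Propositions \ref{prop:FL} and \ref{prop:poles}, $\Phi\varepsilon$ is a horizontal isomorphism over $\OO^\dagger$ from $\sigma_x^*(\sum_ip^{-i}\bar F^i)$ to $\bar V$. Choose bases of these two modules over $\Z_p[[y]]$. The matrix of $\Phi\varepsilon$ and its inverse have entries in $\OO^\dagger$. By Lemma \ref{lem:disc} they involve no negative powers of $y$. So they have entries in $\Z_p[[y]]$, and we may reduce modulo $p$.
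\end{proof}

\section{Semistability}\label{sec:semistable}

We treat curves first, and then pass to a base of any dimension.

\subsection{Curves}
A flat subbundle $W\subset V$ has Deligne extension $\bar W$ equal to its saturation in $\bar V$. Its degree is zero by the residue formula. In particular $\deg\bar E=\deg\bar V=0$.

\begin{proposition}\label{prop:curve}
Let $S=Y$ be a complex curve.
\begin{enumerate}[(a)]
\item The Higgs bundle $(\bar E,\theta)$ is semistable.
\item If $W$ is an irreducible subquotient of $V$, then $\gr\bar W$ is stable of degree zero.
\item If $V$ is semisimple, then $(\bar E,\theta)$ is polystable.
\end{enumerate}
\end{proposition}

\begin{proof}
We use two standard facts about spreading out. First, if a logarithmic connection has no flat subbundle of degree $\ge0$ other than zero and itself, the same is true of a general specialization. Indeed, such subbundles are parametrized by a locally closed subscheme of finitely many Quot schemes. Second, a non-split extension of logarithmic connections or of Higgs bundles stays non-split under a general specialization, since a splitting is a solution of a finite linear system.

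A counterexample is defined over a finitely generated $\Q$-algebra. By these facts it specializes to a counterexample over a number field $K$. Enlarge $K$ so that all the subbundles under consideration are defined over it, and choose a large $p$ as in Section \ref{sec:boundary}.

Let $G\subset\bar E_k$ be a $\theta$-stable subbundle, and let $G^\flat\subset\bar V_k$ be the saturation of $\Phi(\Fr^*G)$. By \eqref{eq:cartier} it is $\nabla$-stable. At $x\in D$, the operator $\exp(h\,\Fr^*\Theta)$ preserves $\Fr^*G\otimes k((y))$ and has determinant one on it. By Proposition \ref{prop:boundary}, the isomorphism $\det\Phi\colon\Fr^*\det G\to\det G^\flat$ on $Y_k$ therefore extends to an isomorphism on $\bar Y_k$. Thus
\begin{equation}\label{eq:degree-p}
\deg G^\flat=p\deg G.
\end{equation}

(a) Let $\mu\ge0$ be the largest degree of a $\theta$-stable subsheaf of $\bar E_k$. It is attained by a subbundle $G$. Then $\gr G^\flat$ is a $\theta$-stable subsheaf of $\bar E_k$ of degree $p\mu$. So $\mu=0$, and $\bar E_k$ is semistable. Hence so is $\bar E$.

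(b) Choose a composition series of $V$ in which $W$ occurs, with factors $W_1,\dots,W_m$. Passing to graded objects gives a filtration of $\bar E$ by Higgs subsheaves of degree zero. By (a) these are subbundles, and the successive quotients $\gr\bar W_j$ are semistable of degree zero.

For large $p$ the reductions of the $\bar W_j$ are stable connections of degree zero. So a strict chain of flat subbundles of degree zero in $\bar V_k$ has length at most $m$. By \eqref{eq:degree-p}, a strict chain of Higgs subbundles of degree zero in $\bar E_k$ also has length at most $m$. The same bound then holds for $\bar E$. So our filtration cannot be refined, and each $\gr\bar W_j$ is stable.

(c) Let $\pi$ be a horizontal endomorphism of $\bar V_k$, and consider $\Phi^{-1}\pi\Phi$ on $Y_k$. It commutes with the connection \eqref{eq:cartier}, and hence with its $p$-curvature, which is $-\Fr^*\Theta$ \cite[Theorem 2.8]{OV}. It therefore commutes with $\nabla^{\mathrm{can}}$. By Cartier descent it equals $\Fr^*\pi'$ for a Higgs endomorphism $\pi'$. As $\Fr^*\pi'$ commutes with $\Fr^*\Theta$, it also equals $\Phi_x^{-1}\pi\Phi_x$. So $\pi'$ is regular at each $x\in D$.

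Apply this to the projectors of a decomposition of $\bar V$ into $m$ irreducible summands. We obtain a decomposition of $\bar E_k$ into $m$ nonzero Higgs summands, necessarily of degree zero. By the bound on chains, none of them has a proper nonzero Higgs subbundle of degree zero. So every Higgs subbundle of degree zero in $\bar E_k$ is a summand. Since $p$ can be taken arbitrarily large, the same holds for $\bar E$.
\end{proof}

\subsection{Higher-dimensional bases}
We need two general results on logarithmic Higgs sheaves. Let $(\mathcal G,\theta)$ be a torsion-free slope semistable logarithmic Higgs sheaf on $(\bar S,D)$, with vanishing rational Chern classes.
\begin{enumerate}[(i)]
\item (Langer \cite{Lan}.) The sheaf $\mathcal G$ is locally free. For any map $\nu$ from a smooth projective curve to $\bar S$, every subsheaf of $\nu^*\mathcal G$ that is stable under $\nu^*T_{\bar S}(-\log D)$ has degree $\le0$. (Local freeness is proved there in large characteristic, and the complex case follows by spreading out.)
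\item (Arapura \cite{Ara}.) If $\theta$ is nilpotent and $\mathcal L$ is ample, then the complex $(\mathcal G\otimes\Omega^\bullet_{\bar S}(\log D)\otimes\mathcal L,\theta)$ has no hypercohomology in degrees above $\dim S$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (b) is Proposition \ref{prop:curve}(b). The residues of $\bar V$ are nilpotent, so its rational Chern classes vanish \cite[Appendix B]{EV}. The sheaf $\bar E$ has the same Chern classes.

Let $\mathcal G\subset\bar E$ be a Higgs subsheaf, and fix a polarization. Take a general complete intersection curve $C$ for a multiple of the polarization. It is transverse to $D$ and avoids the locus where $\bar E$ or $\mathcal G$ is not locally free. Then $\bar E|_C$ is the Higgs bundle of the restricted family, and $\mathcal G|_C$ is a Higgs subsheaf of it. By Proposition \ref{prop:curve}(a), $\deg\mathcal G|_C\le0$. So $\bar E$ is slope semistable, and it is locally free by (i).
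\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:package}]
(a) Any two points of $S$ lie in the image of a smooth connected curve. After a finite cover of that curve, the local monodromies are unipotent. So we may assume that $S$ is such a curve. Then $\gr\bar W$ is a Higgs subsheaf of degree zero in $\bar E$, so it is a subbundle by semistability. Thus $\gr\bar W\to\bar E$ is injective on every fibre. It follows that $W_s\cap F^i_s$ is the fibre of the vector bundle $\bar W\cap\bar F^i$.

For the last assertions, take $W$ to be spanned by one flat section. If $S$ is simply connected, this shows that each $F^i$ is flat, so $\theta=0$.

(b) The dual of $\bar E$ is also semistable with vanishing Chern classes. The dual of $\bar\HT$ is a subbundle of it killed by the Higgs field. The dual of $\bigoplus_{j\ge i}\bar E^j$ is a Higgs subbundle of it. By (i), every quotient of $\nu^*\bar\HT$, and also $\nu^*\det\bar F^i$, has degree $\ge0$.

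(c) The complex in (ii) for $\bar E$ is graded by the sum of the Hodge degree and the form degree. Its top graded piece is $\bar\HT\otimes\omega_{\bar S}(D)\otimes\mathcal L$, placed in cohomological degree $\dim S$.
\end{proof}

\section{Weights and semisimplicity}\label{sec:weights}

It remains to treat families with a geometric fibre. We follow Deligne's deduction of semisimplicity from purity.

In the setting of Section \ref{sec:models}, Propositions \ref{prop:FL} and \ref{prop:poles} give $V^\dagger[1/p]$ a connection and a Frobenius structure over $R^\dagger[1/p]$. It is thus an overconvergent $F$-isocrystal on $\operatorname{Spec}R/p$.

\begin{lemma}\label{lem:fibres}
The fibre of this $F$-isocrystal at a closed point $x$ is $TP_\epsilon(A_x)[1/p]$ with its cyclotomic Frobenius.
\end{lemma}

\begin{proof}
Let $n$ be the multiplicative order of $z(x)$, which is prime to $p$. Base change $\tilde A$ along the map of monoids $\mathbb N\to C_n$, and complete at $p$, to obtain an algebra $\tilde A_n$. Its reduction modulo $p$ is the product of the fibres $A_{x'}$ over the points with $z(x')^n=1$.

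The ring $\Sph[C_n]$ is \'etale over $\Sph$ at $p$, so absolute and relative $THH$ of $\tilde A_n$ agree. By naturality in the monoid, the restriction of $(\hat V,\Phi)$ to the Teichm\"uller points $z^n=1$ is computed by the cyclotomic spectrum $THH(\tilde A_n)\otimes\Z_p$.

There is a map of cyclotomic rings $\Z_p\to THH(\F_p)$ that is an equivalence on $C_p$-Tate constructions \cite[\S IV.4]{NS}. As an $S^1$-module, $THH(\tilde A_n)\otimes\Z_p$ lies in the thick subcategory generated by $\Z_p$. So the induced cyclotomic map to $THH(\tilde A_n\otimes\F_p)$ is an equivalence on $C_p$-Tate constructions, and hence on $TP$.
\end{proof}

Call a smooth and proper category over $\overline\Q$ \emph{pure} if the following holds for a model over a number field and almost all primes. If the residue field is $\F_q$, the eigenvalues of the $q$-power Frobenius on $TP_\epsilon[1/p]$ of the reduction are algebraic numbers, all of whose complex absolute values equal $q^{-\epsilon/2}$. Up to normalization, this is the property in the noncommutative Weil conjecture \cite{Tab}.

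Geometric categories are pure. Indeed, $TP_\epsilon$ of an admissible subcategory is a summand of $TP_\epsilon(X)$. After inverting $p$, the latter has a filtration with quotients $H^{2i-\epsilon}_{\mathrm{crys}}(X)(i)$ \cite{BMS}, and these have weight $-\epsilon$ \cite{KM}.

We use two theorems about overconvergent $F$-isocrystals, with $\overline\Q_p$-coefficients, on a smooth geometrically connected curve over $\F_q$. Both are reviewed in \cite[\S3]{DAd}.
\begin{enumerate}[(i)]
\item (Abe \cite{Abe}.) For each irreducible one there is $\lambda\in\overline\Q_p^{\times}$ with the following property. Its Frobenius eigenvalues at any closed point $x$ are $\lambda^{\deg x}$ times algebraic numbers, all of whose complex absolute values are $1$.
\item (Weil II \cite{KedW,AC}.) A pure one is semisimple as an overconvergent isocrystal, that is, after forgetting Frobenius.
\end{enumerate}

\begin{proposition}\label{prop:pure}
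Let $\CC$ be a smooth and proper family over a smooth connected curve $Y$ over $\overline\Q$. If one fibre is pure, then every fibre is pure and $(V,\nabla)$ is semisimple.
\end{proposition}

\begin{proof}
Passing to a finite cover or a dense open subset does not affect semisimplicity. So we may assume that the local monodromies are unipotent. Choose a model as in Section \ref{sec:models}, marking the pure fibre $s_0$ and any other point $s_1$.

Apply (i) to an irreducible constituent of $V^\dagger[1/p]$ on a component of $\operatorname{Spec}R/p$. Evaluate at the reduction of $s_0$, using Lemma \ref{lem:fibres}. For almost all $p$, we find that $\lambda$ is algebraic with all absolute values $q^{-\epsilon/2}$. Hence $V^\dagger[1/p]$ is pure of weight $-\epsilon$, and so the fibre at $s_1$ is pure.

Now let $W\subset V$ be a flat subbundle, which we may assume is defined over $K$. Take a large $p$ as in Section \ref{sec:boundary}. By (ii) there is a horizontal projector of $V^\dagger[1/p]$ onto $W^\dagger[1/p]$, defined over a finite extension of $\Q_p$. By Lemma \ref{lem:disc} it extends across the residue disc of each puncture. It is therefore an analytic endomorphism of $\bar V$ on $\bar Y$, and it is algebraic by rigid GAGA. So $\bar W\subset\bar V$ has a flat complement over an extension of $K$. Since this is a linear condition, it has one over $K$.
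\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semisimple}]
Every smooth connected variety receives a map from a curve that is surjective on fundamental groups. So it suffices to prove semisimplicity of the pullback to a curve $Y\to S$, and we may assume unipotent local monodromy.

Suppose that some flat subbundle $\bar W\subset\bar V$ on $\bar Y$ has no flat complement. Spread out the family, the geometric fibre with its embedding, the map $Y\to S$ and the subbundle over a finitely generated $\Q$-algebra. Specializing at a general closed point gives the same situation over $\overline\Q$, with $S$ still connected.

The geometric fibre is pure. Joining points of $S$ by curves, Proposition \ref{prop:pure} shows that every fibre is pure. The same proposition, applied to $Y$, gives a contradiction. The assertions about $\bar E$ follow from Proposition \ref{prop:curve}(c) and \cite{Sim}.
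\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cy}]
Cap product with a generator of $HH_n$ identifies $HH^j$ with $HH_{n-j}$. So $HH_m=0$ for $m>n$, and by duality also for $m<-n$. Moreover $\theta|_{\bar\HT}\ne0$, because $\kappa\neq0$.

Let $m$ be largest with $\theta^m|_{\bar\HT}\ne0$, so that $1\le m\le n$. The iterates of $\theta$ embed
\[ \bigoplus_{j=0}^m\bar\HT\otimes T_{\bar S}(-\log D)^{\otimes j} \]
as a Higgs subsheaf of $\bar E$. Semistability gives $\deg\bar\HT\le\frac m2(2g(\bar S)-2+\#D)$, and Corollary \ref{cor:package}(b) gives $\deg\bar\HT\ge0$. This proves the inequalities.

Suppose that $\bar E$ is polystable and $\deg\bar\HT=0$. Then the quotient map of Higgs bundles $\bar E\to(\bar\HT,0)$ has a section. The image of this section is killed by $\theta$. Since $\theta$ is homogeneous, it also kills the top component of the section, which is the inclusion of $\bar\HT$. This is a contradiction, so Theorem \ref{thm:semisimple} gives the last assertion.
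\end{proof}

\appendix
\section{Clearing denominators in a homotopy idempotent}\label{app:idempotent}

An idempotent in homology lifts to a coherent one, but this involves infinitely many higher homotopies. The following lemma says that their denominators grow at most linearly.

\begin{lemma}\label{lem:idempotent}
Let $\mathcal E$ be a weight-graded dg algebra over $\Z[s]$, where $s$ has degree zero and weight one. Let $e\in H_0(\mathcal E[1/s])$ be an idempotent of weight zero. For some $n\ge1$ there is a map
\[ \Z[s,b]/(b^2-s^nb)\to\mathcal E \]
in the homotopy category of weight-graded dg $\Z[s]$-algebras, with $b$ of weight $n$ and $b/s^n\mapsto e$.
\end{lemma}

\begin{proof}
For a sufficiently large power $s_0$ of $s$, we can write $e=\alpha/s_0$ with $\alpha^2=s_0\alpha$ in $H_0(\mathcal E)$. So it suffices to treat the universal case
\[ U=\Z[s_0]\langle\alpha,\eta\rangle,\qquad d\eta=\alpha^2-s_0\alpha. \]
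We rescale weights so that $s_0$ and $\alpha$ have weight one and $\eta$ has weight two.

The algebra $U/s_0$ is the cobar construction computing $\operatorname{Ext}(\Z,\Z)$ over $\Z[x]/x^3$, with $x$ in odd degree. The minimal resolution alternates multiplication by $x$ and $x^2$. So the Ext groups lie in word length $2j$ and weight $3j$, and in word length $2j+1$ and weight $3j+1$. The homological degree in $U$ is the weight minus the word length. Hence $H_j(U/s_0)$ is concentrated in weights $3j$ and $3j+1$.

The weight $w$ part of $U[1/s_0]/U$ has an exhaustive filtration whose quotients are the weight $w'$ parts of $U/s_0$, for $w'>w$. Therefore
\begin{equation}\label{eq:vanishing-line}
H_j(U[1/s_0]/U)=0\quad\text{in weights }w\ge3j+1.
\end{equation}

The idempotent $\alpha/s_0$ splits the free rank one module over the weight zero part of $U[1/s_0]$. So it defines an algebra map $\Z\times\Z\to U[1/s_0]$, and hence a map
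\[ \Z[s_0,b]/(b^2-s_0^3b)\to U[1/s_0],\qquad b\mapsto s_0^2\alpha. \]
The cobar--bar resolution of the source has one generator in each degree $j\ge0$, of weight $3(j+1)$. The obstruction to deforming the map into $U$ on that generator lies in $H_j(U[1/s_0]/U)$ in weight $3(j+1)$. It vanishes by \eqref{eq:vanishing-line}, and the lemma follows by induction on $j$.
\end{proof}

\end{document}
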